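\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\Q{{\mathbb Q}_p}
\def\O{{\mathcal O}}
\def\OF{{\mathcal O}_F}
\def\T{{\mathcal T}}
\def\P{{\mathbb P}^1}
\def\D{{\mathbf D}}
\def\p{{\mathfrak p}}
\def\ind{\operatorname{ind}}
\def\Hom{\operatorname{Hom}}
\def\sm{\pi^{\rm sm}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{definit}{Definition}[subsection]
\newtheorem{prop}[definit]{Proposition}
\newtheorem{lem}[definit]{Lemma}
\newtheorem{thm}[definit]{Theorem}
\newtheorem{cor}[definit]{Corollary}

\title[Finite length for Banach representations of ${\rm GL}_2(F)$]{Finite length and reduction modulo $p$ for unitary Banach representations of ${\rm GL}_2(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Aim and contents}

\subsection{Aim of the paper}
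In \cite{BB}, Berger and Breuil study the universal unitary completion $\widehat\pi$ of the locally algebraic principal series $\pi$ of ${\rm GL}_2(\Q)$ attached to an irreducible crystalline representation. They show that $\widehat\pi$ is non zero, topologically irreducible and admissible, and they describe its dual by a $(\varphi,\Gamma)$-module. They also discuss Breuil's conjecture, since proved in \cite{Be}, that its reduction modulo $p$ has finite length and a prescribed semi-simplification.

Now let $F$ be any finite extension of $\Q$, with uniformizer $\varpi_F$, and put $G={\rm GL}_2(F)/\varpi_F^{\mathbb Z}$. The space $\widehat\pi$ is still defined, but for $F\ne\Q$ the finiteness statements are false. Already in small weights, its reduction is a universal supersingular module, which is not admissible \cite{Wu} and has infinite length (see \cite[\S1]{GP}). Our aim is to construct a category of Banach spaces in which finite length, simplicity and the semi-simplified reduction are recovered for every $F$.

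A finitely presented smooth representation of $G$ modulo $p$ has an Euler characteristic $\chi$, computed on the tree. We call a unitary Banach representation \emph{finitely presented} if it has a $G$-stable unit ball with finitely presented reduction, and we give it the Euler characteristic of that reduction. In both settings, we call an object \emph{balanced} if $\chi=0$ and $\chi\geq0$ on all its finitely presented subobjects.

\begin{thm}\label{A}
1) The finitely presented unitary Banach representations of $G$ form an abelian category, in which every morphism has closed image.

2) Such a representation $\Pi$ is balanced if and only if it has a $G$-stable unit ball with balanced reduction.

3) The balanced Banach representations form an abelian category with finite dimensional Hom spaces, in which every object has finite length. The reduction in 2) has finite length among balanced smooth representations, and its semi-simplification $\overline\Pi$ depends only on $\Pi$.
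\end{thm}

An irreducible locally algebraic principal series $\pi$ has two ``Frobenius eigenvalues'' $\alpha,\beta$ (\S\ref{defpi}). Call $\pi$ \emph{allowed} if they are integral, which is necessary for $\widehat\pi\neq0$.

\begin{thm}\label{B}
If $\pi$ is allowed, then $\widehat\pi$ is a simple balanced Banach representation, and its semi-simplified reduction is locally constant under unramified variation of $\pi$. On locally algebraic representations of finite length with allowed constituents, the functor $\pi\mapsto\widehat\pi$ is exact, fully faithful and preserves length.
\end{thm}

The second sentence is a $p$-adic counterpart of the $\ell$-adic theorem of Vign\'eras that motivates \cite[\S1.2]{BB}. The theory also turns upper bounds for reductions into equalities. We normalize ${\rm val}(\varpi_F)=1$.

\begin{thm}\label{C}
Suppose that the smooth part of $\pi$ is unramified and that $0<{\rm val}(\alpha)<1$. Let $\sigma=\bigotimes_j{\rm Sym}^{t_j}$ be the Serre weight of dimension $>1$ with the same highest weight character as the algebraic part of $\pi$. Assume either that ${\rm val}(\alpha)<1/2$, or that all $t_j\geq1$ and $\dim\sigma>2$. Then $\widehat\pi$ has a $G$-stable unit ball whose reduction is isomorphic to $(\ind_K^G\sigma)/T$, where $K={\rm GL}_2(\OF)$.
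\end{thm}

There is no restriction here on $p$, on $F$ or on the size of the weights. Finally, the isomorphism of \cite[Th.~8.1.1]{BB} and Colmez's exact sequence extend to all balanced Banach representations (Cor.~\ref{D}).

\subsection{Why balanced representations?}
The $p$-adic argument which replaces Galois theory here is semistable reduction. The representation $\pi$ is presented by a finite dimensional diagram on the tree, and $\chi$ is a stability condition on diagrams in the sense of King \cite{Ki}. Langton's method \cite{La} produces a lattice whose reduction is still semistable, and this lattice controls $\widehat\pi$.

Several ingredients have antecedents. Diagrams come from \cite{SS} and \cite{Pa}, and Vign\'eras \cite{Vi} used lattices in them to study invariant norms. That finitely presented smooth representations modulo $p$ form an abelian category is Shotton's theorem \cite{Sh}. The balanced condition is modelled on Cohn's torsion modules over free ideal rings \cite[\S3.2]{Cohn}, and \S\ref{tree} should be seen as an equivariant form of his theory. The smallest models of \S\ref{bal} are analogous to Hu's canonical diagrams \cite{Hu}. The contribution of this paper is the passage to Banach spaces.

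Th.~\ref{B} requires $\widehat\pi\ne0$. This is the irreducible principal series case of the conjecture of \cite{BS} for ${\rm GL}_2(F)$. Cases of it are in \cite{BB}, \cite{Vi}, \cite{dI}, \cite{AKS}, \cite{As} and \cite{CEG}, and we give a direct proof in \S\ref{nonzero}. Th.~\ref{C} is due to Buzzard and Gee \cite{BG} for $F=\Q$ and $p>2$. For $F$ unramified and slopes in $(0,1)$, Ghate and Pandey \cite{GP} show that certain subquotients of the reduction of the standard lattice are quotients of universal supersingular modules, and they check non-vanishing for small weights. Their exceptional case also occurs at slope $1/2$.

These results fall short of a Langlands correspondence for ${\rm GL}_2(F)$. We attach no Galois representation to a balanced object, and a simple balanced object need not be topologically irreducible. The method also uses the tree in an essential way, so it says nothing in higher rank.

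\subsection{Some notations and contents}
The coefficient field $E$ is a finite extension of $\Q$, enlarged when needed, with integers $\O$, uniformizer $\varpi$ and residue field $k$. The residue field $k_F$ of $F$ has $q$ elements. We write $\ind$ for compact induction and $X^\vee=\Hom_\O(X,E/\O)$. A \emph{ball} in a Banach representation is an open bounded $G$-stable $\O$-submodule.

In \S\ref{tree} and \S\ref{banach}, $G$ is any amalgam $K_1*_IK_2$ of profinite groups along a proper open subgroup, and $q_i=[K_i:I]$. In particular Th.~\ref{A} holds for every reductive group of semi-simple rank one over $F$, modulo a lattice in its centre. From \S\ref{ps} on, $G={\rm GL}_2(F)/\varpi_F^{\mathbb Z}$. We prove Th.~\ref{A} in \S\ref{banach}, Th.~\ref{B} in \S\ref{ps} and Th.~\ref{C} in \S\ref{red}. The link with $(\varphi,\Gamma)$-modules is in \S\ref{phigamma}.

\section{Diagrams on the tree}\label{tree}
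This section is elementary and treats two settings at once. In the first, representations are smooth, on torsion $\O$-modules, and $\ell$ denotes length. In the second, they are $E$-vector spaces which are unions of finite dimensional continuous $I$-representations, and $\ell$ denotes dimension. ``Finite'' means that $\ell$ is finite.

\subsection{The Euler characteristic}
A \emph{diagram} $D=(D_1\leftarrow D_0\rightarrow D_2)$ consists of a finite representation $D_0$ of $I$, finite representations $D_i$ of $K_i$, and $I$-maps $\iota_i:D_0\to D_i$. It defines a coefficient system on the tree $\T$ of the amalgam, with chain complex
$$C_1(D)=\ind_I^GD_0\ \xrightarrow{\ \partial=(\iota_1,-\iota_2)\ }\ C_0(D)=\ind_{K_1}^GD_1\oplus\ind_{K_2}^GD_2$$
and homology $H_1(D)$, $H_0(D)$. A short exact sequence of diagrams gives a six-term exact sequence in homology. We set
$$\chi(D)=\ell(D_1)/q_1+\ell(D_2)/q_2-\ell(D_0).$$
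This is additive and takes values in a discrete subgroup of $\mathbb Q$. We call $D$ \emph{acyclic} if $H_0(D)=H_1(D)=0$.

\begin{lem}\label{peel}
1) If $\iota_1$ and $\iota_2$ are injective, then $H_1(D)=0$ and each $D_i$ injects into $H_0(D)$.

2) If $H_0(D)=0$, then $\chi(D)\le0$, with equality if and only if $D$ is acyclic.

3) Every $D$ has a subdiagram $D^\circ$ such that $H_0(D^\circ)=0$ and the two maps of $D/D^\circ$ are injective.
\end{lem}
\begin{proof}
The support of a non zero $1$-chain is a finite forest with at least two leaves. Under the hypothesis of 1), its boundary is non zero at each leaf. This gives 1).

Suppose that, say, $N=\ker\iota_1\neq0$, and let $D'=(0\leftarrow N\to\langle K_2\iota_2N\rangle)$. Let $R$ be the kernel of the surjection $\ind_I^{K_2}N\to D'_2$. Then
$$H_0(D')=0,\qquad H_1(D')=\ind_{K_2}^GR,\qquad \chi(D')=-\ell(R)/q_2 .$$
Induction on $\ell(D_0)$, applied to $D/D'$, gives 3). It also gives 2), since $0\to H_1(D')\to H_1(D)\to H_1(D/D')\to0$ is exact, and since a diagram with injective maps and $H_0=0$ is zero by 1).
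\end{proof}

The proof shows that an acyclic diagram is a successive extension of diagrams $(0\leftarrow N\to\ind_I^{K_2}N)$ and $(\ind_I^{K_1}N\leftarrow N\to0)$. We call these \emph{elementary}.

\begin{definit}
A diagram $D$ is balanced if $\chi(D)=0$ and $\chi(D')\ge0$ for every subdiagram $D'$.
\end{definit}

By additivity, a subdiagram or quotient of a balanced diagram is balanced as soon as its $\chi$ is zero, and extensions of balanced diagrams are balanced. The image of a morphism of balanced diagrams has both $\chi\geq0$ and $\chi\le0$. Hence its kernel, image and cokernel are balanced. We will use this formal argument for representations as well.

\begin{cor}\label{exact}
Acyclic diagrams are balanced. A balanced diagram has $H_1=0$, so that $H_0$ is exact on balanced diagrams.
\end{cor}
\begin{proof}
The quotients of an acyclic diagram have $H_0=0$, hence $\chi\le0$. If $D$ is balanced, then $\chi(D^\circ)\geq0$, so $D^\circ$ is acyclic and $H_1(D)=H_1(D/D^\circ)=0$.
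\end{proof}

\subsection{Finitely presented representations}
A \emph{subdiagram} of a representation $\pi$ is a diagram $S$ with $S_0\subset S_i\subset\pi$. It is a \emph{model} if $H_0(S)\to\pi$ is bijective. We call $\pi$ \emph{finitely presented} if $\pi\simeq H_0(D)$ for a diagram $D$. The image of $D$ in $\pi$ is then a model.

For $S\subset\pi$, define $S^+$ by $S^+_0=S_1+S_2$ and $S_i^+=\langle K_iS_0^+\rangle$, and let $S^{+n}$ be the iterates. Their union is the subrepresentation $\langle S\rangle$ generated by $S$. The map $H_0(S)\to H_0(S^+)$ is onto. Therefore $H_0(S^+/S)=0$ and $\chi(S^+)\le\chi(S)$, and $S^+$ is a model if $S$ is one.

If $D\subset D'$ are two models, then $D'/D$ is acyclic by the long exact sequence. Any two models lie in a third, so $\chi(\pi):=\chi(D)$ is well defined. Since $\T$ is contractible, $H_0$ of the constant system $\pi$ is $\pi$. So if subdiagrams $Y^n$ increase, exhaust $\pi$ and have acyclic successive quotients, then each of them is a model.

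\begin{lem}\label{key}
Let $D$ be a model of $\pi$.

1) Let $S\subset\pi$ and $\pi'=\langle S\rangle$. Then $S^{+n}$ is a model of $\pi'$ for large $n$, and
$$-\ell(D_0)\le\chi(D\cap\pi')\le\chi(\pi')\le\chi(S).$$
If $\chi(D\cap\pi')=\chi(\pi')$, then $D\cap\pi'$ is a model of $\pi'$.

2) An increasing sequence of finitely presented subrepresentations of $\pi$ on which $\chi$ is bounded above is stationary.
\end{lem}
\begin{proof}
Let $\pi'$ be any subrepresentation and put $Y^n=D^{+n}\cap\pi'$. If $Y^n\subset X\subset\pi'$ is a subdiagram, then $X/Y^n$ embeds in an acyclic diagram $D^{+m}/D^{+n}$. By Cor.~\ref{exact}, $\chi(Y^n)\le\chi(X)$, and in case of equality $X/Y^n$ is acyclic. Thus $\chi(Y^n)$ is non-decreasing. If it is bounded, then $Y^n$ is a model of $\pi'$ as soon as $\chi(Y^n)$ takes its largest value.

In 1), we have $\chi(Y^n)\le\chi(S^{+j})\le\chi(S)$ for $j$ large. So $\chi(Y^n)$ is bounded above, and the non-increasing sequence $\chi(S^{+j})$ is bounded below. The latter is then eventually constant, and $S^{+(j+1)}/S^{+j}$ is eventually acyclic by Lem.~\ref{peel}. This proves 1).

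In 2), take for $\pi'$ the union. Each $Y^n$ lies in a model of some term of the sequence, so $\chi(Y^n)$ is bounded and $\pi'$ is finitely generated.
\end{proof}

\begin{prop}\label{shotton}
Finitely presented representations are stable under kernels, cokernels and extensions, and $\chi$ is additive on them.
\end{prop}
\begin{proof}
Cokernels are handled by the right exactness of $H_0$, and images by Lem.~\ref{key}. Let $0\to\pi'\to\pi\to\pi''\to0$ be exact with $\pi''$ finitely presented.

If $\pi$ is finitely presented, Lem.~\ref{key} gives a model $D$ of $\pi$ whose image $D''$ is a model of $\pi''$. As $H_1(D'')=0$, the diagram $D\cap\pi'$ is a model of $\pi'$, and $\chi$ is additive.

If $\pi'$ is finitely presented, choose $S\subset\pi$ mapping onto a model of $\pi''$, and a model $D'$ of $\pi'$ containing $S\cap\pi'$. Then $S+D'$ is a model of $\pi$ by the five lemma.
\end{proof}

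\subsection{Balanced representations}\label{bal}
A finitely presented $\pi$ is \emph{balanced} if $\chi(\pi)=0$ and $\chi(\pi')\geq0$ for all finitely presented $\pi'\subset\pi$. By Lem.~\ref{key}, this holds if and only if some model is balanced, and then all models are. More generally $H_0(D)$ is balanced for any balanced diagram $D$, because $D/D^\circ$ is a model of it.

\begin{prop}\label{cohn}
Balanced representations are stable under kernels, cokernels and extensions. Let $\pi$ be balanced, with model $D$.

1) If $\pi'\subset\pi$ is balanced, then $D\cap\pi'$ is a model of $\pi'$. In particular, $\pi$ has length at most $\ell(D_0)$ in the category of balanced representations.

2) There is a smallest model of $\pi$, and it is functorial. In particular, Hom spaces between balanced representations are finite.
\end{prop}
\begin{proof}
Stability is formal. In 1), we have $0\le\chi(D\cap\pi')\le\chi(\pi')=0$, so Lem.~\ref{key} applies. A non zero balanced diagram has $D_0\ne0$, which gives the bound.

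Let $f:\pi\to\pi'$ be a morphism of balanced representations and $D'$ a model of $\pi'$. For large $n$, the diagram $D\cap f^{-1}(D')$ is the kernel of a map $D\to D'^{+n}/D'$ with acyclic target. It is therefore a model of $\pi$, by Cor.~\ref{exact}. Taking $f={\rm id}$ gives the smallest model, and the general case gives its functoriality.
\end{proof}

\section{Balanced Banach spaces}\label{banach}
We prove Th.~\ref{A}, and then compare balanced representations over $E$ with their completions.

\subsection{The closed image theorem}
A ball $L$ in a unitary Banach representation $\Pi$ is called \emph{finitely presented}, resp.\ \emph{balanced}, if $L/\varpi L$ is. The same then holds for every $L/\varpi^nL$.

If $L\subset L'$ are two finitely presented balls, then $X=L'/L$ is the cokernel of $L/\varpi^nL\to L'/\varpi^nL'$ for large $n$, and there is an exact sequence
\begin{equation}\label{snake}
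0\to X[\varpi]\to L/\varpi L\to L'/\varpi L'\to X/\varpi X\to0 .
\end{equation}
The outer terms have the same class in the Grothendieck group. So $\chi(\Pi):=\chi(L/\varpi L)$ does not depend on $L$.

\begin{thm}\label{closed}
Let $f:\Pi\to\Pi'$ be a continuous $G$-map, and let $L,L'$ be finitely presented balls. Then $f$ has closed image and finitely presented cokernel. The modules $L\cap\ker f$ and $f(L)$ are finitely presented balls of $\ker f$ and $f(\Pi)$. They are balanced if $L$ and $L'$ are.
\end{thm}
\begin{proof}
We may assume $f(L)\subset L'$. Put $L_n=L\cap f^{-1}(\varpi^nL')$. Let $A_n$ be the image of $L_n$ in $L/\varpi L$, and $B_n$ the image of $\varpi^{-n}f(L_n)$ in $L'/\varpi L'$. The $A_n$ decrease and the $B_n$ increase.

Since $L_n/\varpi^nL$ is the kernel of $f$ modulo $\varpi^n$, each $A_n$ is finitely presented, and is balanced if $L,L'$ are. We have $A_0/A_1\simeq B_0$ and, for $n\geq1$,
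$$A_n/A_{n+1}\simeq L_n/(L_{n+1}+\varpi L_{n-1})\simeq B_n/B_{n-1}.$$
So $B_n$ is finitely presented and $\chi(B_n)=\chi(A_0)-\chi(A_{n+1})$. This is bounded above by Lem.~\ref{key}(1), so the $B_n$ are stationary by Lem.~\ref{key}(2). Hence there is $c\ge1$ such that $A_n=A_c$ and $L_n=L_{n+1}+\varpi L_{n-1}$ for all $n\geq c$.

As $\varpi L_n\subset L_{n+1}$, induction gives $L_n\subset L_{n+1}+\varpi^{n-c+1}L$. By completeness,
$$L_n\subset(L\cap\ker f)+\varpi^{n-c+1}L\qquad(n\geq c).$$
It follows that $L\cap\ker f$ has reduction $A_c$, and that $f(L)$ has reduction $A_0/A_c$. It also follows that $f(\Pi)\cap L'\subset\varpi^{-c}f(L)$, so the image is closed.

Finally, the torsion of $C=L'/f(L)$ is killed by $\varpi^c$. The image of $L'$ in the cokernel is thus isomorphic to $\varpi^cC$. Its reduction is the kernel of $C/\varpi^{c+1}C\to C/\varpi^cC$, which is finitely presented.
\end{proof}

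This proves Th.~\ref{A}(1), and shows that $\chi$ is additive on finitely presented Banach representations.

\subsection{Semistable reduction}
A \emph{lattice} in a diagram $D$ over $E$ is a triple of stable $\O$-lattices compatible with $\iota_1,\iota_2$. Lattices exist by compactness. We call a lattice balanced if its reduction is.

\begin{thm}\label{langton}
1) A balanced Banach representation has a balanced ball.

2) A balanced diagram over $E$ has a balanced lattice.
\end{thm}
\begin{proof}
We follow Langton's method and treat both cases together. Let $L^0$ be a finitely presented ball, resp.\ a lattice. A subobject of $\overline L{}^0=L^0/\varpi L^0$ means a finitely presented subrepresentation, resp.\ a subdiagram. Let $m_0\le0$ be the minimum of $\chi$ on subobjects. If $m_0=0$ we are done.

Otherwise choose $B^0$ minimal among the subobjects with $\chi=m_0$. This is possible in case 1): by Lem.~\ref{key}, such a subobject is generated by its intersection with a fixed model. The proper subobjects of $B^0$ have $\chi>m_0$, and the subobjects of $Q^0=\overline L{}^0/B^0$ have $\chi\geq0$. Let $L^1\subset L^0$ be the inverse image of $B^0$. There is an exact sequence
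$$0\to Q^0\to\overline L{}^1\to B^0\to0 .$$
In case 1), $L^1$ is therefore again finitely presented. Repeating, we get $L^n,B^n,Q^n$ and $m_n$. The exact sequence shows that $m_{n+1}\geq m_n$. In case of equality, $B^{n+1}\to B^n$ is onto and $\chi(B^{n+1}\cap Q^n)=0$.

Assume that the process never stops. After renumbering, $m_n=m<0$ for all $n$. Then $Q^{n+1}=Q^n/(B^{n+1}\cap Q^n)$, and the kernels of $Q^0\to Q^n$ form an increasing sequence with $\chi=0$. This sequence is stationary, by Lem.~\ref{key}(2) or by finiteness. So we may assume that every $B^{n+1}\to B^n$ is bijective, that is,
$$L^{n+1}=L^{n+2}+\varpi L^n,\qquad L^{n+2}\cap\varpi L^n=\varpi L^{n+1}.$$

Put $L^\infty=\bigcap_nL^n$. The first equality gives $L^{n+1}\subset L^{n+2}+\varpi^{n+1}L^0$ by induction, so $L^\infty$ maps onto $B^0$ by completeness. The second gives $L^\infty\cap\varpi L^0=\varpi L^\infty$. Thus $L^\infty[1/p]$ is a finitely presented closed subrepresentation, resp.\ a subdiagram, with $\chi=m<0$. This is a contradiction.
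\end{proof}

\begin{proof}[End of the proof of Th.~\ref{A}]
Suppose that $\Pi$ has a balanced ball $L$, and let $\Pi'\subset\Pi$ be closed and finitely presented. By Th.~\ref{closed} applied to $\Pi\to\Pi/\Pi'$, the ball $L\cap\Pi'$ is finitely presented. Its reduction embeds in $L/\varpi L$, so $\chi(\Pi')\geq0$. With Th.~\ref{langton}, this proves 2).

Stability of balanced objects under kernels and cokernels is formal. For two balanced balls, all terms of \eqref{snake} are balanced, so $\overline\Pi$ is well defined. It is additive in exact sequences by Th.~\ref{closed}, and it is non zero when $\Pi\neq0$. Hence $\Pi$ has finite length. Finally $\Hom_G(L,L')$ is $\varpi$-adically separated, and its reduction embeds in the finite group $\Hom_G(L/\varpi L,L'/\varpi L')$. It is therefore of finite type over $\O$.
\end{proof}

\subsection{Completion}\label{compl}
Let $\pi$ be a balanced representation over $E$, with model $D$, and let $M\subset D$ be a balanced lattice. As $H_1(M/\varpi M)=0$, the module $\Theta=H_0(M)$ is torsion free. It is a finitely generated $\O[G]$-submodule which spans $\pi$. So if $\widehat\Theta$ is its $\varpi$-adic completion, $\widehat\pi=\widehat\Theta[1/p]$ is the universal unitary completion of $\pi$. The ball $\widehat\Theta$ has reduction $H_0(M/\varpi M)$. Hence $\widehat\pi$ is balanced, and it is zero if and only if $M/\varpi M$ is acyclic.

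\begin{thm}\label{gaga}
The functor $\pi\mapsto\widehat\pi$ is exact on balanced representations. Every balanced closed subrepresentation of $\widehat\pi$ is of the form $\widehat{\pi'}$ with $\pi'\subset\pi$ balanced.
\end{thm}
\begin{proof}
By Prop.~\ref{cohn}, a short exact sequence of balanced representations comes from a sequence $0\to D'\to D\to D''\to0$ of balanced diagrams. Choose balanced lattices $M'$, $M''$ at the two ends. Take a lattice in $D$ whose image contains $M''$, intersect it with the inverse image of $M''$, and add $\varpi^{-n}M'$ for large $n$. The result $M$ is an extension of $M''$ by $\varpi^{-n}M'$, so it is balanced. Applying $H_0$ gives a short exact sequence of torsion free modules, which stays exact after completion.

Now let $\Pi'\subset\widehat\pi$ be balanced. Put $L=\widehat\Theta$, $L'=L\cap\Pi'$ and $L''=L/L'$. These are balanced balls by Th.~\ref{closed} and Th.~\ref{langton}. Let $S_n$ be the kernel of $M/\varpi^nM\to L''/\varpi^nL''$. This map factors through a model of the target, so $S_n$ is balanced and $H_0(S_n)=L'/\varpi^nL'$. The image $\overline S_n$ of $S_n$ in $M/\varpi M$ is then balanced, with $H_0(\overline S_n)=L'/\varpi L'$.

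The diagram $S=\ker(M\to L'')=\varprojlim S_n$ is saturated in $M$. Since the $S_n$ are finite, $S/\varpi S=\overline S_n$ for large $n$. Thus $S[1/p]$ is a balanced subdiagram of $D$, with balanced lattice $S$. Put $\pi'=H_0(S[1/p])\subset\pi$. The map from the completion of $H_0(S)$ to $L'$ is bijective modulo $\varpi$, hence bijective. So $\widehat{\pi'}=\Pi'$.
\end{proof}

\begin{cor}\label{ff}
If $\pi$ is a simple balanced representation, then $\widehat\pi$ is zero or simple. On balanced representations all of whose simple subquotients have non zero completion, $\pi\mapsto\widehat\pi$ is fully faithful and preserves length.
\end{cor}
\begin{proof}
Only fullness needs an argument. The graph of a morphism $\widehat\pi_1\to\widehat\pi_2$ is $\widehat{\pi'}$ for some balanced $\pi'\subset\pi_1\oplus\pi_2$. The kernel and cokernel of $\pi'\to\pi_1$ have zero completion, so they vanish. Thus $\pi'$ is the graph of a morphism.
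\end{proof}

\section{Principal series of ${\rm GL}_2(F)$}\label{ps}
We now specialize to $G={\rm GL}_2(F)/\varpi_F^{\mathbb Z}$ and prove Th.~\ref{B}.

\subsection{Definition of $\pi$ and first results}\label{defpi}
Let $K_1=K$, let $I$ be the upper Iwahori subgroup, and let $K_2=\langle I,w\rangle$ with $w=\mat01{\varpi_F}0$. Then $q_1=q+1$, $q_2=2$, and $\T$ is the barycentric subdivision of the Bruhat--Tits tree. Put $t=\mat{\varpi_F}001$, and let $K(n)$ be the $n$-th principal congruence subgroup.

Fix integers $r_\tau\geq0$ indexed by the embeddings $\tau:F\to E$, and $\lambda\in E$ with $\lambda^2=\prod_\tau\tau(\varpi_F)^{r_\tau}$. Let $\rho$ be the space of polynomials $u$ in $z=(z_\tau)$ of degree at most $r_\tau$ in $z_\tau$. The element $g=\mat abcd$ acts by
\begin{equation}\label{action}
(gu)(z)=\lambda^{-{\rm val}(\det g)}\prod_\tau\big(\tau(a)-\tau(c)z_\tau\big)^{r_\tau}\;u\Big(\frac{dz-b}{a-cz}\Big),
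\end{equation}
where $F$ acts on the variable $z_\tau$ through $\tau$. The highest weight vector is $1$, and $t\cdot1=\lambda\cdot1$.

Let $\sm={\rm Ind}_B^G(\xi_1\otimes\xi_2)$ be an irreducible smooth principal series (unnormalized induction). Set
$$\pi=\sm\otimes\rho,\qquad\alpha=\lambda\,\xi_2(\varpi_F),\qquad\beta=q\lambda\,\xi_1(\varpi_F).$$
Then $\alpha\beta=q\lambda^2$. The representation $\pi$ is irreducible \cite{Pr}. Up to a unitary twist and an extension of $E$, every irreducible locally algebraic principal series with unitary central character has this form. Fix $n\geq1$ such that $\xi_1$ and $\xi_2$ are trivial on $1+\varpi_F^n\OF$, and put
$$D_1^{\rm sm}=(\sm)^{K(n)},\qquad D_0^{\rm sm}=D_2^{\rm sm}=D_1^{\rm sm}\cap wD_1^{\rm sm},\qquad D=D^{\rm sm}\otimes\rho .$$

\begin{prop}\label{psbal}
The representation $\pi$ is balanced. Hence so is $\widehat\pi$, and its semi-simplified reduction has length at most $2q^{n-1}\dim\rho$. This reduction is unchanged when $\xi_1\otimes\xi_2$ is multiplied by ${\rm unr}(y)\otimes{\rm unr}(y^{-1})$ with $y$ close to $1$.
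\end{prop}
\begin{proof}
Since $\sm$ is generated by its $K(n)$-invariants, the theorem of Schneider and Stuhler \cite[Th.~II.3.1]{SS} says that $D^{\rm sm}$ is a model of $\sm$. So $D$ is a model of $\pi$. Counting orbits on $\P(F)$ gives $\dim D_1^{\rm sm}=(q+1)q^{n-1}$ and $\dim D_0^{\rm sm}=2q^{n-1}$. Thus $\chi(\pi)=0$, and $\pi$ is balanced because it is irreducible. The bound follows from \S\ref{compl} and Prop.~\ref{cohn}.

When $y$ varies, restriction of functions to $K$ identifies the diagrams $D$, except for the action of $w$ on $D_2$, which is continuous in $y$. For $y$ close to $1$, a balanced lattice therefore remains a lattice, with the same reduction.
\end{proof}

\subsection{Non-vanishing}\label{nonzero}
Let $e_n$ be the projector of $\sm$ onto its $K(n)$-invariants, and let $U=q\,e_nt$, acting on $D_1^{\rm sm}$. We recall the following from \cite[\S4.1]{Ca}. The operator $U$ is the sum of the $\mat{\varpi_F}b01$ for $b\in\varpi_F^n\OF/\varpi_F^{n+1}\OF$, and $U^m=q^me_nt^m$. Its non zero eigenvalues are those of $qt$ on the Jacquet module of $\sm$, namely $\xi_2(\varpi_F)$ and $q\xi_1(\varpi_F)$. So the non zero eigenvalues of $\lambda U$ are $\alpha$ and $\beta$.

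\begin{thm}\label{nv}
We have $\widehat\pi\ne0$ if and only if $\alpha,\beta\in\O$.
\end{thm}
\begin{proof}
If $\widehat\pi\neq0$, then $\pi$ has an invariant norm. An element of ${\mathbb Z}[G]$ has the eigenvalues $\alpha$ and $\beta$ on $D_1^{\rm sm}\otimes1$, so they are integral.

Conversely, suppose that $\alpha,\beta\in\O$ and $\widehat\pi=0$. If $M\subset D$ is a balanced lattice, then $M/\varpi M$ is acyclic. So $\partial$ is bijective between the $\varpi$-adic completions of $C_1(M)$ and $C_0(M)$. We invert $p$, and regard the value of a chain on an edge or a vertex as an element of $\pi$.

Fix $0\ne f\in D_1^{\rm sm}$. For $u\in\rho$, let $c_u$ be the unique completed $1$-chain whose boundary is $f\otimes u$, placed at the vertex $K$. By uniqueness, $u\mapsto c_u$ is $K(n)$-equivariant. The representation $\rho$ is absolutely irreducible under every open subgroup. Schur's lemma therefore gives $c_u(e)=c(e)\otimes u$, where $c$ is a $K(n)$-invariant chain with coefficients in $D^{\rm sm}$. Summing $\partial c$ over the vertices at distance less than $2m$ from $K$, we get
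\begin{equation}\label{flux}
f=-\sum_{e\in Kt^mI/I}c(e).
\end{equation}

For $e=gt^mI$ with $g\in K$, write $c(e)=gt^mh$ with $h\in D_0^{\rm sm}$. With $u=g\cdot1$, we have $c_u(e)=gt^m(\lambda^{-m}h\otimes1)$. These $u$ form a bounded set, and each $c_u$ tends to zero at infinity. Hence $\lambda^{-m}h\to0$ as $m\to\infty$, uniformly in $g$.

For $m\geq n$, the $K(n)$-orbit of $e$ has $q^{m-n}$ elements. Its contribution to the sum in \eqref{flux} is
$$q^{m-n}g\,e_nt^mh=q^{-n}g\,(\lambda U)^m(\lambda^{-m}h).$$
The eigenvalues of $\lambda U$ are integral, so its powers are bounded. All the contributions thus tend to zero uniformly in the finite dimensional space $D_1^{\rm sm}$. The ultrametric inequality gives $f=0$, a contradiction.
\end{proof}

Th.~\ref{B} follows from Prop.~\ref{psbal}, Th.~\ref{nv}, Th.~\ref{gaga} and Cor.~\ref{ff}. We also obtain a uniqueness statement.

\begin{cor}
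If $\pi$ embeds in a balanced Banach representation $\Pi$, then its closure in $\Pi$ is isomorphic to $\widehat\pi$.
\end{cor}
\begin{proof}
The map $\widehat\pi\to\Pi$ is injective by simplicity, and has closed image by Th.~\ref{closed}.
\end{proof}

\section{Balanced representations and $(\varphi,\Gamma)$-modules}\label{phigamma}
We adapt constructions of Colmez \cite{Col} and of Schneider, Vign\'eras and Z\'abr\'adi \cite{SVZ}. Once \S\ref{banach} is known, the arguments are formal. Except in Cor.~\ref{D}, coefficients are torsion.

\subsection{Duality}
Let $D$ be a balanced diagram. The maps $\ind_I^{K_i}D_0\to D_i$ are onto, since otherwise their images would give a subdiagram with $\chi<0$. Let $R_i$ be their kernels and put
$$\check D=(R_1^\vee\leftarrow D_0^\vee\rightarrow R_2^\vee).$$
Let $\delta:C^0\to C^1$ be the Pontryagin dual of $\partial$, and let $C_c^0\to C_c^1$ be the subcomplex of cochains with finite support.

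\begin{lem}\label{dual}
The diagram $\check D$ is balanced, and it is acyclic if $D$ is. The map $C_c^0\to C_c^1$ is injective with cokernel $H_0(\check D)$.
\end{lem}
\begin{proof}
For an $I$-submodule $W\subset D_0$, the subdiagram generated by $W$ has
$$\chi=\ell(W)-\sum_i\ell(R_i\cap\ind_I^{K_i}W)/q_i .$$
We have $\sum_i\ell(R_i)/q_i=\ell(D_0)$ and $R_i^\perp\cap\ind W^\perp=(R_i+\ind W)^\perp$. It follows that the subdiagram of $\check D$ generated by $W^\perp$ has the same $\chi$. So $\check D$ is balanced. The functor $D\mapsto\check D$ is exact and preserves elementary diagrams, hence acyclic ones.

Inducing the sequences $0\to D_i^\vee\to\ind_I^{K_i}D_0^\vee\to R_i^\vee\to0$ gives
$$0\to C_c^0\to C_c^1\oplus C_c^1\to C_0(\check D)\to0 .$$
The map $\delta$ is the first arrow followed by the difference map, whose kernel is $C_1(\check D)$. So on $C_c^0$ it has kernel $H_1(\check D)=0$ and cokernel $H_0(\check D)$.
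\end{proof}

Let $\pi$ be balanced with model $D$. We put
$$\check\pi=H_0(\check D),\qquad\D(\pi)\boxtimes\P=\ker(C^0/C_c^0\to C^1/C_c^1).$$
On all cochains, $\delta$ is onto with kernel $\pi^\vee$. The snake lemma gives
\begin{equation}\label{colmez}
0\to\pi^\vee\to\D(\pi)\boxtimes\P\to\check\pi\to0 .
\end{equation}
The three terms are exact in $D$ and vanish on acyclic diagrams. They are therefore exact contravariant functors of $\pi$.

\subsection{The isomorphism}
The middle term of \eqref{colmez} is the space of germs of cocycles near the boundary $\P(F)$ of $\T$. It is thus the space of sections of an equivariant sheaf on $\P(F)$. Let $\D(\pi)$ be its sections over $\OF$. This is a module over $\O[[\OF]]$ through $\mat1{\OF}01$. It carries an action of $\Gamma=\mat{\OF^\times}001$ and the operators $\varphi=t$ and $\psi=t^{-1}\circ{\rm Res}_{\varpi_F\OF}$. It is \'etale, in the sense that
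$$\D(\pi)=\bigoplus_{b\in\OF/\varpi_F}\mat1b01\varphi(\D(\pi)).$$
We do not claim that it is finitely generated.

Take for $D$ the smallest model. Let $\T_0$ be the half-tree rooted at $K$ whose set of ends is $\OF$, and let $\T_m$ be its part at distance at least $m$ from the root. Let $Z_m$ be the compact module of cocycles on $\T_m$. Then $\D(\pi)=\varinjlim Z_m$. We call a subset \emph{bounded} if it lies in the image of some $Z_m$.

\begin{thm}\label{bbiso}
The map $\mu\mapsto({\rm Res}_{\OF}t^n\mu)_{n\geq0}$ is an isomorphism from $\pi^\vee$ onto the space $(\varprojlim_\psi\D(\pi))^{\rm b}$ of bounded $\psi$-compatible sequences.
\end{thm}
\begin{proof}
Let $W\subset D_0$ be the image of $R_i$ under the projection of $\ind_I^{K_i}D_0$ onto the identity coset. Then $R_i\subset\ind_I^{K_i}W$. So $D$ has an elementary quotient with edge space $D_0/W$, whose kernel is again a model. By minimality $W=D_0$. This means that the space attached to a vertex is spanned by the spaces of any $q_i-1$ of its edges. Consequently each $Z_m\to Z_{m+1}$ is injective: a cocycle on $\T_m$ is determined by its germ.

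The subgraphs $t^{-n}\T_m$ increase with $n$ and exhaust $\T$. Injectivity of our map follows, and its values lie in $Z_0$. Conversely, let $(v_n)$ be $\psi$-compatible with all $v_n\in Z_m$. The cocycles $t^{-n}v_n$ on $t^{-n}\T_m$ have compatible germs. They therefore glue to a cocycle on $\T$, that is, to an element of $\pi^\vee$.
\end{proof}

Now let $\Pi$ be a balanced Banach representation with balanced ball $L$. Apply the above functors to the injections $\varpi:L/\varpi^nL\to L/\varpi^{n+1}L$, pass to the inverse limit, and invert $p$. We get $\D(\Pi)$, $\D(\Pi)\boxtimes\P$ and a balanced Banach representation $\check\Pi$. A sequence in $\D(\Pi)$ is bounded if a non zero multiple of it is integral and bounded modulo every $\varpi^n$. The transition maps are onto, so \eqref{colmez} stays exact in the limit.

\begin{cor}\label{D}
For every balanced $\Pi$, and in particular for $\Pi=\widehat\pi$, we have $\Pi^*\simeq(\varprojlim_\psi\D(\Pi))^{\rm b}$, and there is an exact sequence
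$$0\to\Pi^*\to\D(\Pi)\boxtimes\P\to\check\Pi\to0 .$$
\end{cor}

\section{Reduction modulo $p$}\label{red}
For $F=\Q$, one usually bounds the reduction from above by a supersingular representation and concludes by irreducibility \cite{Br}. We show that this method works for every $F$, and deduce Th.~\ref{C}.

\subsection{Universal supersingular modules}
Let $j$ run through the embeddings $k_F\to k$, and let $0\le t_j\le p-1$, not all zero. We realize the irreducible representation $\sigma=\bigotimes_j{\rm Sym}^{t_j}$ of $K$ on polynomials in the $z_j$, as in \eqref{action}. The group $I$ acts on $1\in\sigma$ by $\eta\mat abcd=\prod_jj(a)^{t_j}$. The coefficient $\kappa(u)$ of $\prod_jz_j^{t_j}$ in $u$ is an eigenfunctional for the conjugate character $\eta^w$.

Let $P=\ind_I^K\eta^w$, with generator $e$. Let $b$ run through representatives of $k_F$, and put $s_b=\mat b110$ and $g_b=s_bw=\mat{\varpi_F}b01$. By Frobenius reciprocity, $\kappa$ gives an embedding
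\begin{equation}\label{theta}
\theta:\sigma\to P,\qquad\theta(u)=\pm\kappa(u)\,e+\sum_bu(b)\,s_be .
\end{equation}
Let $v\in\ind_K^G\sigma$ be the vector $1$ placed at the origin. The $K$-span of $wv$ is a copy of $P$, with $e=wv$. The Hecke operator $T$ of \cite{BL} is the endomorphism which restricts to $\theta$ on $\sigma$. In particular $Tv=\sum_bg_bv$.

\begin{lem}\label{ss}
The representation $(\ind_K^G\sigma)/T$ is a simple balanced representation.
\end{lem}
\begin{proof}
Let $W=kv\oplus kwv$ and $S=(\sigma\oplus P\leftarrow W\to W)$. The natural maps $\ind_K^G\sigma\to H_0(S)\to\ind_K^G\sigma$ compose to the identity, and the first is onto. So $S$ is a model, and our representation is $H_0$ of
$$D=(\sigma\oplus P/\theta(\sigma)\leftarrow W\to W).$$
The two maps of $D$ are injective, and $\chi(D)=0$. By Prop.~\ref{cohn}, it suffices to show that $\chi(D')>0$ for every subdiagram $D'\ne0,D$.

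This is clear if $D'_0=0$, and $D_0'=W$ forces $D'=D$. So let $D'_0$ be a line. If it is not stable under $w$, then $D_2'=W$ and $D_1'\neq0$, so $\chi(D')>0$. If it is stable under $w$, then $\eta=\eta^w$. In that case $\sigma$ is the Steinberg representation and $P/\theta(\sigma)$ is trivial. The line projects non-trivially to both, so $D'_1=D_1$ and $\chi(D')\geq1/2$.
\end{proof}

\begin{lem}\label{upper}
Let $L_0$ be any ball in a non zero balanced Banach representation. If $Q$ is a simple balanced representation, then every surjection $Q\to L_0/\varpi L_0$ is an isomorphism.
\end{lem}
\begin{proof}
Choose a balanced ball $L$, scaled so that $L_0\subset L$ and $L_0\not\subset\varpi L$. The composite $Q\to L_0/\varpi L_0\to L/\varpi L$ is a non zero morphism of balanced representations. It is therefore injective.
\end{proof}

\subsection{Slopes between $0$ and $1$}
We now prove Th.~\ref{C}. The characters $\xi_i$ are unramified and $0<{\rm val}(\alpha)<1$. Then $\beta=q\lambda^2/\alpha$ is integral, so $\widehat\pi\ne0$. Write $\bar\tau:k_F\to k$ for the reduction of $\tau$. The weight $\sigma$ is defined by
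$$\prod_jj(a)^{t_j}=\prod_\tau\bar\tau(a)^{r_\tau}\qquad(a\in k_F^\times).$$
Let $\p=\tau(\varpi_F)\O$, which does not depend on $\tau$.

Let $0\neq f\in\sm$ be $I$-invariant and supported on the big cell. Then $\sum_bg_bf=\xi_2(\varpi_F)f$. Put $[u]=f\otimes u$ for $u\in\rho$. By \eqref{action},
\begin{equation}\label{rel}
\alpha\,[u]=\sum_bg_b\,[u(b+\varpi_Fz)].
\end{equation}
Let $L_0\subset L_1\subset L_2$ be the closed $\O[G]$-submodules of $\widehat\pi$ generated respectively by $[1]$, by $[1]$ and the $[z_\tau]$ with $r_\tau>0$, and by all $[u]$ with $u$ integral. They are balls, since $\pi$ is irreducible. By \eqref{rel} we have $\alpha L_2\subset L_0+\p L_2$, and so
$$L_2\subset\alpha^{-1}L_0 .$$
Put $J=\p L_1$. Then $\p L_0\subset J\subset\varpi L_0$ and $\p^2L_2\subset J$. We regard $L_0/J$ as a $k$-vector space through the Teichm\"uller map $k\to\O/\p$.

For $g\in I$, formula \eqref{action} shows that $g[1]-\eta(g)[1]\in\p L_1+\p^2L_2=J$. We thus get $K$-maps
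$$j_1:\ind_I^K\eta\to L_0/J,\qquad j_2:P\to L_0/J,$$
sending the generators to $[1]$ and $w[1]$. Let ${\rm pr}:\ind_I^K\eta\to\sigma$ be the surjection sending the generator to $1$. By \eqref{theta} and by \eqref{rel} for $u=1$,
\begin{equation}\label{j}
j_2\circ\theta\circ{\rm pr}=\alpha\,j_1 .
\end{equation}

We claim that $\alpha^{-1}J\subset\varpi L_0$. If ${\rm val}(\alpha)<1/2$, this follows from $\alpha^{-1}J\subset\p\alpha^{-2}L_0$. Suppose instead that all $t_j\geq1$ and $\dim\sigma>2$. Then each $z_j$ lies in $\sigma$, and $\kappa(z_j)=0$. By \eqref{rel} and \eqref{theta},
$$\alpha[z_\tau]\equiv\sum_b\tau(b)\,g_b[1]\equiv j_2\theta(z_{\bar\tau})\pmod J .$$
By \eqref{j}, the right hand side is divisible by $\alpha$ in $L_0/J$. Hence $\alpha L_1\subset\alpha L_0+\p L_1$, which forces $L_1=L_0$. The claim follows, because ${\rm val}(\alpha)<1$.

By \eqref{j}, $\alpha$ kills $j_1(\ker{\rm pr})$. By the claim, $j_1(\ker{\rm pr})$ then vanishes in $L_0/\varpi L_0$. We obtain a surjection $\ind_K^G\sigma\to L_0/\varpi L_0$ sending $v$ to $[1]$. It sends $Tv$ to $\sum_bg_b[1]=\alpha[1]=0$, so it factors through $(\ind_K^G\sigma)/T$. Lemmas \ref{ss} and \ref{upper} now give
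$$L_0/\varpi L_0\simeq(\ind_K^G\sigma)/T .$$
This proves Th.~\ref{C}. \qed

\end{document}
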